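# The motivic Fundamental Lemma as an isomorphism of motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forey, Loeser and Wyss proved Geometric Stabilization and the Fundamental Lemma as identities in Grothendieck rings of motives. Their Fundamental Lemma holds after multiplication by an auxiliary factor. We lift Geometric Stabilization to an isomorphism of relative Chow motives. For elliptic endoscopic groups we lift the Fundamental Lemma to an isomorphism between motives of affine Springer fibres. For all endoscopic groups we remove the auxiliary factor. The main tool is a support theorem for Chow motives.

## 1. Introduction

All fields have characteristic zero. Put $\Lambda=\mathbb Q(\mu_\infty)\subset\overline{\mathbb Q}_\ell$. Let $\mathrm{DA}(S)$ be the category of étale motives over $S$ with coefficients in $\Lambda$, and $\mathrm{DA}_c(S)$ its constructible part. Write $V\langle n\rangle=V(n)[2n]$ and $\mathbb L=[\mathbf 1\langle-1\rangle]$. For $f:Z\to\operatorname{Spec}K$ put $h(Z)=f_*\mathbf 1$.

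Let $G$ be a quasi-split reductive group with cocharacter lattice $\mathbb X$, roots $\Phi$, Weyl group $W$, Chevalley base $\mathfrak c$ and discriminant $\mathfrak D_G$. Let $H$ be the endoscopic group of a datum $(\kappa,\rho_\kappa)$ [N, §1.8]. Here $\kappa:\mathbb X\to\Lambda^\times$ has finite order, and $\rho_\kappa$ is a torsor under a finite group $\Theta$ that acts on $\mathbb X$ and fixes $\kappa$. The roots of $H$ are the $\alpha\in\Phi$ with $\kappa(\alpha^\vee)=1$.

### 1.1. Previous results

Ngô [N] proved the Fundamental Lemma and Geometric Stabilization using $\ell$-adic perverse sheaves. Yun [Y] obtained an isomorphism of $\ell$-adic complexes in the parabolic setting, using a correspondence due to Ngô. Goresky, Kottwitz and MacPherson [GKM] compared the homology of affine Springer fibres of unramified elements, assuming purity.

The best motivic result I know for general $G$ is that of Forey, Loeser and Wyss [FLW], which builds on [GWZ]. They prove Geometric Stabilization and its non-standard variant in a Grothendieck ring tensored with $\mathbb Q$. They deduce an identity of motivic orbital integrals [FLW, Theorem 6.1.1]:
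$$A_a\,O^\kappa_a=A_a\,\mathbb L^{r(a_H)}\,O^{\rm stab}_{a_H}.\tag{1}$$
The factor $A_a$ is the class of a commutative algebraic group, which in general has an abelian part. They ask for a non-virtual version [FLW, §1.3].

Related non-virtual results exist in type A. Hoskins and Pepin Lehalleur [HPL] treat the absolute motives of the $\mathrm{SL}_n$ and $\mathrm{PGL}_n$ Higgs moduli spaces. Maulik, Shen and Yin [MSY] decompose the relative motives of compactified Jacobians and $\mathrm{GL}_n$ Hitchin systems.

### 1.2. New results

Let $X/k$ be a smooth projective geometrically connected curve of genus $g_X$, with a point $\infty\in X(k)$. Let $D$ be the square of a line bundle, with $\deg D>\max(0,2g_X-2)$. Take $G$ and $H$ over $X$, with $\rho_\kappa$ trivialized at $\infty$.

Let $A=\widetilde{\mathcal A}^{\rm ani}$ be the anisotropic Hitchin base with a chosen regular lift at $\infty$. Let $\nu:A_H\hookrightarrow A$ be the endoscopic base, and $\pi:M\to A$ the coarse Hitchin fibration. The lattice $\mathbb X$ acts on the relative Chow motive $E_G=\pi_*\mathbf 1$ and decomposes it into generalized eigenspaces $E_{G,\kappa}$ (§3.1). The stable part is $E_{G,1}$.

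**Theorem A.** *Put $r=\frac12(|\Phi|-|\Phi_H|)\deg D$.*

1. *There is an isomorphism $\nu^*E_{G,\kappa}\cong E_{H,1}\langle-r\rangle$ in $\mathrm{DA}_c(A_H)$. If $k=\bar k$, then $E_{G,\kappa}\cong\bigoplus_H\nu_*E_{H,1}\langle-r\rangle$, summed over the pointed endoscopic data with character $\kappa$.*
2. *If $G_1,G_2$ have isogenous root data in the sense of [N], then $E_{G_1,1}\cong E_{G_2,1}$ over their common base.*

Now take $G$ and $H$ over an arbitrary field $K$. Let $a_H\in\mathfrak c_H(K[[t]])$ have generically regular semisimple image $a\in\mathfrak c(K[[t]])$, and put
$$r(a_H)=\tfrac12\bigl(\operatorname{val}\mathfrak D_G(a)-\operatorname{val}\mathfrak D_H(a_H)\bigr).$$
Let $N_G,N_H$ be the reduced affine Springer fibres of the Kostant elements. The reduced affine Grassmannian $\Pi$ of the regular centralizer $J_a$ acts on both. The character $\kappa$ defines a character of $\Pi$ through $\Pi\to\mathrm{Gr}_H\to\pi_1(H)$.

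Consider the lattice of elements $\lambda(t)\in\Pi$, where $\lambda$ is a cocharacter of $J_a$ over $\bar K((t))$. Let $L\subset\ker\kappa$ be a sufficiently small Galois-stable sublattice of finite index. Then $\bar N_G=N_G/L$ and $\bar N_H=N_H/L$ are proper, and $\Pi/L$ is an affine algebraic group [KL; N, §§3.4, 3.8]. The isotypic parts below are defined in §2. They do not depend on $L$, since changing $L$ amounts to dividing by a finite subgroup of $\ker\kappa$.

We call $H$ *elliptic* if $\mathbb X^{W_H\rtimes\Theta}$ consists of central cocharacters of $G$.

**Theorem B.** *If $H$ is elliptic, then*
$$h(\bar N_G)_\kappa\cong h(\bar N_H)_1\langle-r(a_H)\rangle\quad\text{in }\mathrm{DA}_c(K).$$

This gives isomorphisms on cohomology in each degree, with no hypothesis of purity and no restriction on the ramification of $a$.

**Corollary C.** *For every $H$, elliptic or not,*
$$[h(\bar N_G)_\kappa]=\mathbb L^{r(a_H)}[h(\bar N_H)_1]\quad\text{in }K_0(\mathrm{DA}_c(K)).$$
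*Moreover (1) holds without $A_a$, in the ring over $K$ where motivic integrals take their values (in which $\mathbb L$ and all $1-\mathbb L^{-i}$ are invertible).*

For non-elliptic $H$ I prove only this virtual local statement. The borderline degree $\deg D=2g_X-2$, allowed in [FLW], is not treated.

The key step is to show that certain intersection forms are algebraically trivial, hence tensor-nilpotent. The use of $\delta$-regularity and of top-degree cohomology is Ngô's. The use of intersection forms follows de Cataldo and Migliorini [dCM], and the use of weights follows Wildeshaus [W2]. We use neither the decomposition theorem nor any known case of the Fundamental Lemma.

## 2. Preliminaries on motives

We use the following standard facts. Chow groups have coefficients in $\Lambda$.

**(M1)** There are six operations, with localization, continuity and a compatible $\ell$-adic realization [Ay, CD]. Morphisms satisfy Galois descent. Restriction to geometric points is conservative on $\mathrm{DA}_c$, and universal homeomorphisms induce equivalences. The theory extends to Artin stacks by smooth descent [Kh, Appendix A]. For a proper Deligne–Mumford morphism $f$, the object $f_*\mathbf 1$ can be computed on the relative coarse space and commutes with base change.

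**(M2)** There is a weight structure on $\mathrm{DA}_c(S)$ [Bo, He]. For $V,V'$ of weight zero and $j$ an open immersion, $\operatorname{Hom}(V,V')\to\operatorname{Hom}(j^*V,j^*V')$ is surjective. Suppose $A$ is smooth, $M$ has finite quotient singularities and pure dimension $\dim A+d$, and $\pi:M\to A$ is projective. Then the fundamental class gives $\mathbf 1_M\cong\pi^!\mathbf 1\langle-d\rangle$, and $\pi_*\mathbf 1$ has weight zero.

**(M3)** For $Z$ projective over a field, $\operatorname{Hom}(h(Z),h(Z)^\vee\langle-n\rangle)=\mathrm{CH}_n(Z\times Z)$, compatibly with proper pushforward.

**(M4)** The $\ell$-adic realization is conservative on summands of sums of twists of motives of abelian varieties. This follows from theorems of Kimura, Lieberman and Jannsen; see [W1, §1].

**Lemma 2.1.** *Let $u$ be an endomorphism of $V\in\mathrm{DA}_c(S)$. If $u_{\bar s}$ is nilpotent, then $u$ is nilpotent on a dense open subset of $\overline{\{s\}}$. If this holds for all $s\in S$, then $u$ is nilpotent.*

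*Proof.* The first claim follows from Galois descent and continuity. For the second, let $j,i$ be complementary open and closed immersions with $j^*u=0$ and $i^*u=0$. The first equation shows that $u$ factors through $V\to i_*i^*V$. The second shows that this map composed with $u$ is zero. So $u^2=0$. Apply this to powers of $u$, using Noetherian induction. ∎

A morphism $f$ of $\mathrm{DA}_c(K)$ is *$\otimes$-nilpotent* if $f^{\otimes n}=0$ for some $n$. Such morphisms form an ideal. Since $\mathrm{DA}_c(K)$ is rigid, a $\otimes$-nilpotent endomorphism is nilpotent [AK, §7.4]. We need the following form of the Voevodsky–Voisin theorem [V].

**Lemma 2.2.** *Let $K$ be algebraically closed, $S/K$ smooth and connected, and $V,V'\in\mathrm{DA}_c(K)$. For $f:V_S\to V'_S$ and $s,s'\in S(K)$, the difference $f_s-f_{s'}$ is $\otimes$-nilpotent. In particular, algebraically trivial correspondences are $\otimes$-nilpotent.*

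*Proof.* We may assume $S$ is an affine curve. View $f$ as a map $M(S)\otimes V\to V'$, where $M(S)$ is the homological motive. We have $M(S)=\mathbf 1\oplus M_1$, where $M_1$ is the 1-motive of a semiabelian variety, so $\operatorname{Sym}^nM_1=0$ for large $n$ [AEH]. The $n$-th tensor power of $[s]-[s']:\mathbf 1\to M_1$ factors through $\operatorname{Sym}^nM_1$. ∎

**Isotypic parts.** Let a commutative algebraic group $Q/K$ act on $Z$, and let $\kappa$ be a Galois-invariant character of $\pi_0(Q_{\bar K})$. For sufficiently divisible $n$, the finite group $F=Q[n](\bar K)$ surjects onto $\pi_0$. The projector
$$e=|F|^{-1}\sum_{f\in F}\kappa(f)^{-1}f^*$$
is defined over $K$. Its image is $h(Z)_\kappa$. By Lemma 2.2, $Q^0(\bar K)$ acts unipotently. So over $\bar K$ this image is the generalized $\kappa$-eigenspace of any finitely generated subgroup surjecting onto $\pi_0$.

## 3. A support theorem for Chow motives

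### 3.1. Statement

A *good fibration* consists of the following data.

- A projective morphism $\pi:M\to A$, with $A$ smooth and $M$ having finite quotient singularities.
- A smooth commutative group scheme $P/A$, of finite type and relative dimension $d$, acting on $M$.
- An equivariant open immersion $P\subset M$ that is dense in every fibre.
- A homomorphism $\mathbb X\to P(A)$ that surjects onto every $\pi_0(P_{\bar z})$.

We require *$\delta$-regularity*: for every $z\in A$, the dimension $\delta(z)$ of the affine part of $P_{\bar z}$ is at most $\operatorname{codim}z$.

Put $E=\pi_*\mathbf 1$. A subgroup of finite index in $\mathbb X$ maps into $P^0(A)$, so it acts unipotently on $E$ by Lemmas 2.1 and 2.2. Hence $E=\bigoplus_\kappa E_\kappa$ is a finite sum of generalized eigenspaces.

Let $A_\kappa$ be the closed set where $\kappa$ factors through $\pi_0(P_{\bar z})$. The fibre $(E_\kappa)_{\bar z}$ is $h(M_{\bar z})_\kappa$ for $z\in A_\kappa$, and is zero otherwise.

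The group $H^{2d}(M_{\bar z})$ is the regular representation of $\pi_0(P_{\bar z})$. So the map $\overline{\mathbb Q}_\ell(-d)\to R^{2d}\pi_*\overline{\mathbb Q}_\ell$ given by $P^0\subset M$, followed by projection to the $\kappa$-part, is an isomorphism over $A_\kappa$:
$$\mathcal H^{2d}(E_\kappa)|_{A_\kappa}\cong\overline{\mathbb Q}_\ell(-d).\tag{2}$$
Here and below, cohomology refers to the $\ell$-adic realization.

**Theorem D.** *An endomorphism of $E_\kappa$ that vanishes at the generic points of $A_\kappa$ is nilpotent.*

### 3.2. Invariant cycles

**Lemma 3.1.** *Let $Q$ be a connected commutative algebraic group over an algebraically closed field, with affine part $R$ and abelian quotient $B$ of dimension $g$. Let $T$ be a smooth connected projective $Q$-variety with an equivariant map $\beta:T\to B$, and let $y\in T$ be fixed by $R$. Suppose $\gamma\in\mathrm{CH}_m(T)$ satisfies $\mathrm{act}^*\gamma=\mathrm{pr}^*\gamma$ on $Q\times T$.*

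*If $m<g$, then $\gamma$ is algebraically trivial. If $m=g$, it is algebraically equivalent to a multiple of $[Qy]$.*

*Proof.* Normalize $\beta(y)=0$ and put $T_0=\beta^{-1}(0)$. The action map $q:Q\times T_0\to T$ is the pullback of the $R$-torsor $Q\to B$. In particular $T_0$ is smooth and connected.

Since $R\cong\mathbb G_m^a\times\mathbb G_a^b$, the map $q^*$ on Chow groups is surjective. Its kernel is the ideal generated by the Chern classes of the line bundles attached to characters of $R$. These bundles come from $\operatorname{Pic}^0(B)$, so the kernel is algebraically trivial. Surjectivity also holds after taking the product with a curve. Hence algebraically trivial classes on $Q\times T_0$ come from algebraically trivial classes on $T$. Thus $q^*$ is injective modulo algebraic equivalence.

Restricting the hypothesis to $Q\times T_0$ gives $q^*\gamma=[Q]\times\gamma|_{T_0}$. The class $\gamma|_{T_0}$ has dimension $m-g$, so it vanishes if $m<g$. If $m=g$, it is algebraically equivalent to a multiple of $[y]$, and $q^*[Qy]=[Q]\times[y]$. ∎

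### 3.3. The intersection form

Fix $z\in A_\kappa$ of codimension $c$. Shrink $A$ so that $S=\overline{\{z\}}$ is smooth, and let $i:S\to A$ be the inclusion. Put $Z=M_{\bar z}$. By (M2) and purity, the natural map $i^!E\to i^*E$ has geometric fibre
$$\epsilon:h(Z)^\vee\langle-d-c\rangle\longrightarrow h(Z).$$

Let $s:Y\to Z_{\rm red}$ be a functorial projective resolution. It is $P_{\bar z}$-equivariant, and the components $Y_j$ of $Y$ are indexed by $j\in\pi_0(P_{\bar z})$. Let $B$ be the abelian quotient of $P^0_{\bar z}$, of dimension $g=d-\delta(z)$.

Each $Y_j$ contains a dense $P^0_{\bar z}$-torsor. By Weil's extension theorem it therefore has an equivariant map to $B$. By Borel's theorem the affine part of $P^0_{\bar z}$ fixes a point $y_j\in Y_j$. The orbit of $y_j$ gives an embedding $\iota_j:B\to Y_j$ that has a retraction.

Let $s_*:h(Y)\langle-c\rangle\to h(Z)^\vee\langle-d-c\rangle$ be the twisted dual of $s^*$. Write $e$ for the $\kappa$-projector on $h(Z)$ or $h(Y)$. Define
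$$\gamma=s^*e\,\epsilon\,s_*\in\operatorname{Hom}(h(Y)\langle-c\rangle,h(Y))=\mathrm{CH}_{d-c}(Y\times Y).$$

**Proposition 3.2.**

(a) *Suppose $u\in\operatorname{End}(E_\kappa)\subset\operatorname{End}(E)$ vanishes on $A\setminus S$. Then $u_{\bar z}=e\epsilon s_*ws^*$ for some $w:h(Y)\to h(Y)\langle-c\rangle$. Consequently $u_{\bar z}^2=e\epsilon s_*w\gamma ws^*$.*

(b) *If $c>\delta(z)$, then $\gamma$ is algebraically trivial. If $c=\delta(z)$, it is algebraically equivalent to a sum $\sum_{j,l}n_{jl}\,\iota_{l*}\iota_j^*$ with $n_{jl}\in\Lambda$.*

(c) *If $z$ is not a generic point of $A_\kappa$, then $\gamma$ is algebraically trivial.*

*Proof.* (a) By localization, $u$ factors through $i_*i^!E\to E$. So $u_{\bar z}=e\epsilon u'$, where $u'\in\mathrm{CH}_{d+c}(Z\times Z)$ by (M3). Pushforward along the proper surjection $s\times s$ is surjective on Chow groups. Hence $u'=s_*ws^*$ for some $w$.

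(b) The map $i^!E\to i^*E$ and the fundamental class commute with smooth base change and with automorphisms of $M$ over the base. Apply this to the base change $P^0\to A$ and the automorphism $(p,m)\mapsto(p,pm)$ of $P^0\times_AM$.

The map $s$ is equivariant, and $e$ commutes with the action because $P$ is commutative. So the pullback of $\gamma$ to $P^0_{\bar z}$ commutes with the universal translation. This says that $\mathrm{act}^*\gamma=\mathrm{pr}^*\gamma$ for the diagonal action on $Y\times Y$.

By $\delta$-regularity, $d-c\le g$. Apply Lemma 3.1 to each $Y_j\times Y_l$ and the point $(y_j,y_l)$. The orbit of this point is the correspondence $\iota_{l*}\iota_j^*$.

(c) We may assume $c=\delta(z)$. The set $S$ is nowhere dense in $A_\kappa$. By (2), the sheaf $\mathcal H^{2d}(E_\kappa)$ has no nonzero subsheaf supported on $S$. So $i_*i^!E_\kappa\to E_\kappa$ is zero on $\mathcal H^{2d}$. Therefore $\gamma$ induces the zero map $H^{2g}(Y)(-c)\to H^{2d}(Y)$.

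Let $\xi\in H^{2g}(Y_j)$ be the $g$-th power of an ample class. Then $\iota_{l*}\iota_j^*\xi\ne0$ in $H^{2d}(Y_l)$. So $\gamma(\xi)=0$ forces $n_{jl}=0$ for all $l$. ∎

**Proof of Theorem D.** Let $u$ vanish at the generic points of $A_\kappa$. Suppose the set of points $z$ where $u_{\bar z}$ is not nilpotent is nonempty. Let $z$ be a generic point of its closure. By Lemma 2.1, $z$ itself belongs to the set. So $z$ is a non-generic point of $A_\kappa$.

Shrink $A$ so that this closure is the smooth variety $S=\overline{\{z\}}$. By Lemma 2.1 a power $u^n$ vanishes on $A\setminus S$. By Proposition 3.2(a) and (c), $u_{\bar z}^{2n}$ factors through an algebraically trivial correspondence. It is nilpotent by Lemma 2.2, a contradiction. So every $u_{\bar z}$ is nilpotent, and Lemma 2.1 finishes the proof. ∎

### 3.4. Two consequences

**Proposition 3.3.** *Let $z$ be a generic point of $A_\kappa$, and put $V=(E_\kappa)_{\bar z}$. Then $V$ is a summand of a sum of copies of $h(B)\langle-c\rangle$. The map $x\mapsto s^*x|_{Y_0}$ is an isomorphism from $H^*(V)$ onto $\iota_{0*}H^*(B)$.*

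*Proof.* After shrinking $A$ we have $A_\kappa=S$, so Proposition 3.2(a) applies to the identity of $E_\kappa$. Thus $\mathrm{id}_V$ factors through $\gamma$. Since $V\neq0$ by (2), part (b) gives $c=\delta(z)$. It also shows that $\mathrm{id}_V$ plus a nilpotent endomorphism factors through a sum of copies of $h(B)\langle-c\rangle$. This proves the first claim.

The equation $e=e\epsilon s_*ws^*$ shows that $s^*$ identifies $H^*(V)$ with the image of $\gamma$ on cohomology. This image is $\kappa$-isotypic, and $P_{\bar z}$ permutes the $Y_j$ transitively. So the image projects injectively to $H^*(Y_0)$.

Each $\iota_j^*$ is surjective, because $\iota_j$ has a retraction. By (b), the projection is therefore either zero or $\iota_{0*}H^*(B)$. It is nonzero by (2). ∎

**Lemma 3.4.** *Let $V,V'$ be motives of weight zero over a variety. Suppose that for each of them, every endomorphism vanishing at the generic points is nilpotent. Then every isomorphism at the generic points extends to a morphism $V\to V'$, and every such extension is an isomorphism.*

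*Proof.* By continuity and (M2), the isomorphism and its inverse extend. For any extensions $\phi,\psi$, both $\psi\phi-1$ and $\phi\psi-1$ are nilpotent. ∎

## 4. Geometric Stabilization

### 4.1. The Hitchin fibration is good

Let $\mathcal M\to A$ be the Hitchin stack, $J$ the regular centralizer, and $\mathcal P$ the Picard stack of $J$-torsors. We use the following geometric results of Ngô. They are stated in [N] over finite fields and hold equally in characteristic zero; compare [FLW, §§3, 4.7].

**(H1)** The stack $\mathcal M$ is smooth, Deligne–Mumford and proper over $A$. Its coarse space is projective over $A$, by Faltings' construction. The stack $\mathcal P$ is smooth and of finite type over $A$. The Kostant section identifies it with a fibrewise dense open substack of $\mathcal M$ [N, §§4.3, 4.14, 4.16, 6.1].

**(H2)** Modification at $\infty$ gives $\mathbb X\to\mathcal P(A)$, surjective on each $\pi_0(\mathcal P_{\bar a})$. The generic fibre of $J_{\bar a}$ has no nonzero cocharacter defined over the function field of $X_{\bar a}$ [N, §§4.10, 5.5].

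**(H3)** Over $\bar k$, the set $A_\kappa$ is the disjoint union of the closed sets $\nu(A_H)$ [N, §6.3].

**(H4)** Over $A_H$ there is a map $J\to J_H$, which is an isomorphism of tori on the $G$-regular semisimple locus $U\subset X\times A_H$. The map $\mathcal P_a\to\mathcal P_{H,a}$ is surjective, with affine kernel $H^0(X,J_{H,a}/J_a)$ of dimension $r$. The character $\kappa$ factors through $\pi_0(\mathcal P_{H,a})$ [N, §§2.5, 4.10, 4.17].

**(H5)** We have $\delta(a)=\frac12\sum_v(d_v-c_v)$. Here $d_v$ is the valuation of the discriminant at $v$, and $c_v$ is the codimension in $\mathfrak t=\mathbb X\otimes k$ of the invariants of local monodromy. The base has dimension $\dim\mathfrak t\cdot(\deg D+1-g_X)+\frac12|\Phi|\deg D$ [N, §§3.7, 4.9, 4.13].

The next lemma is mentioned in the introduction of [N]. We give a proof.

**Lemma 4.1.** *For all $z\in A$, we have $\delta(z)\le\operatorname{codim}z$.*

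*Proof.* Put $K=\overline{k(z)}$, and let $a$ be the corresponding section of $\mathfrak c_D$ over $X_K$. On the regular semisimple locus, $a$ defines a torsor under $W'=W\rtimes\Theta$. Let $\varpi:C\to X_K$ be its smooth completion. There is a tautological invariant section $x$ of $\mathfrak t\otimes\varpi^*D$ lifting $a$.

A derivation $\partial\in\operatorname{Der}_k(K)$ extends uniquely to rational functions on $C$ so as to kill $k(X)$. Let $u\in k(X)$ be an étale coordinate at $v\in X(K)$. Let $w$ be a formal parameter on $C$ with $w^n=u-u(v)$. Then
$$\partial w=-\partial(u(v))/(nw^{n-1}).$$
So $\partial x$ has a pole of order at most $n-1$. It is therefore a global section of
$$\mathcal F=\bigl(\mathfrak t\otimes\varpi_*\omega_{C/X}\bigr)^{W'}\otimes D.$$
If $\partial x=0$, then $\partial$ kills the coefficients of $a$, so $\partial=0$. Hence $\dim\overline{\{z\}}\le h^0(\mathcal F)$.

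Serre duality on $C$ and $\deg D>2g_X-2$ give $H^1(\mathcal F)=0$. The bundle $\mathcal F\otimes D^{-1}$ is dual to $(\mathfrak t^*\otimes\varpi_*\mathcal O_C)^{W'}$. The latter has degree $-\frac12\sum c_v$ by the Chevalley–Weil formula, since $\mathfrak t$ is a self-dual representation. Thus
$$h^0(\mathcal F)=\dim\mathfrak t\cdot(\deg D+1-g_X)+\tfrac12\sum c_v.$$
Now use (H5) and $\sum d_v=|\Phi|\deg D$. ∎

In characteristic zero, coarse spaces commute with base change and products, and preserve flatness. So the coarse space $P\subset M$ of $\mathcal P$ is a flat, hence smooth, group scheme acting on $M$. Thus $M\to A$ is a good fibration, and so is $M_H\to A_H$.

By (H3), $\nu^*E_{G,\kappa}=\nu^!E_{G,\kappa}$, so this motive has weight zero. By Theorem D, the motives $\nu^*E_{G,\kappa}$ and $E_{H,\kappa}\langle-r\rangle$ on $A_H$ satisfy the hypothesis of Lemma 3.4.

### 4.2. The correspondence

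Restrict $\mathcal M$ and $\mathcal P$ to $A_H$. Let $\mathsf P$ be the smooth commutative group algebraic space of $J$-torsors trivialized at $\infty$. It is an extension of $\mathcal P$ by a torus $T_\infty$.

The map $\mathcal P\to\mathcal M\times_{A_H}\mathcal M_H$ is representable, separated and quasi-finite. Normalize the target in $\mathcal P$, and then take a functorial resolution. Both operations commute with smooth base change. We obtain a smooth Deligne–Mumford stack $\Gamma$ with a $\mathsf P$-action, containing $\mathcal P$ as a dense open substack. It has proper equivariant maps
$$\mathcal M\xleftarrow{\ p\ }\Gamma\xrightarrow{\ q\ }\mathcal M_H.$$
This is a version of Ngô's endoscopic correspondence [Y, Appendix A].

Over $U$, the Kostant section identifies Higgs bundles $m$, for either group, with $J$-torsors $\tau(m)$.

**Lemma 4.2.** *The tautological isomorphism $p^*\tau\cong q^*\tau$ over $U\times_{A_H}\mathcal P$ extends uniquely and equivariantly over $U\times_{A_H}\Gamma$.*

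*Proof.* Work on an étale chart of $\Gamma$. The isomorphism is a rational section of a torsor under the torus $J$. The fibres of $U$ are geometrically irreducible. So the only divisors along which the section may be undefined are of the form $U\times_{A_H}\Delta$, with $\Delta$ a prime divisor of the chart.

The valuation of the section along such a divisor is a cocharacter of $J$ defined over $k(\Delta)(X)$. It is zero by (H2). So the section extends in codimension one. It then extends everywhere, since the base is smooth and the torsor is affine over it. Uniqueness and equivariance follow by density. ∎

Automorphisms of Higgs bundles are determined by their restrictions to $U$, so the lemma also shows that $q$ is representable. We have $\dim\Gamma-\dim\mathcal M_H=r$. Purity on the smooth quotient stacks gives a Gysin map $\theta:q_*\mathbf 1\to\mathbf 1\langle-r\rangle$ on $[\mathcal M_H/\mathsf P]$. Pullback by $p$ followed by $\theta$ defines
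$$\phi:\nu^*E_G\longrightarrow E_H\langle-r\rangle.$$
This morphism comes from $\mathrm{DA}(B\mathsf P)$, where $B\mathsf P=[A_H/\mathsf P]$. A uniformizer at $\infty$ lifts $\mathbb X\to\mathcal P(A_H)$ to $\mathsf P(A_H)$, so $\phi$ commutes with $\mathbb X$.

**Proposition 4.3.** *The morphism $\phi$ is an isomorphism on $\kappa$-parts.*

*Proof.* By Lemma 3.4 it suffices to check this at a geometric generic point $\bar z$ of $A_H$. By Lemma 4.1 for $H$, the group $P_{H,\bar z}$ is proper, so it equals $M_{H,\bar z}$. By Proposition 3.3 and (M4), it suffices to check the claim on cohomology.

Use the notation of §3.3. The homomorphism $P_{\bar z}\to P_{H,\bar z}$ extends to an equivariant map $\alpha:Y\to P_{H,\bar z}$. On cohomology, $\phi_{\bar z}$ is a nonzero multiple of $\alpha_*s^*$, because both are given by the closure of the graph of this homomorphism.

Restriction identifies $H^*(P_{H,\bar z})_\kappa$ with $H^*(P^0_{H,\bar z})$. Let $x\in H^*(M_{\bar z})_\kappa$, and let $m$ be the number of components of $Y$ that map to $P^0_{H,\bar z}$. These components are translates of $Y_0$ by elements of $\ker\kappa$. Translations act trivially on $H^*(P^0_{H,\bar z})$. Therefore
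$$(\alpha_*s^*x)|_{P^0_{H,\bar z}}=m\,\alpha_*(s^*x|_{Y_0}).$$
By (H4), $\alpha\iota_0:B\to P^0_{H,\bar z}$ is a translate of an isogeny. So $\alpha_*$ maps $\iota_{0*}H^*(B)$ isomorphically onto $H^*(P^0_{H,\bar z})$. Proposition 3.3 completes the proof. ∎

**Proof of Theorem A.** The locally constant function $\kappa$ on $P_H$ extends to the normal variety $M_H$. Multiplication by it gives $E_{H,1}\cong E_{H,\kappa}$. Part 1 now follows from Proposition 4.3 and (H3).

For part 2, at a generic point $z$ restriction identifies $(E_{G_i,1})_z$ with $h(P^0_{G_i,z})$. These two abelian varieties are isogenous [N, §4.18], so their motives are isomorphic. Apply Theorem D and Lemma 3.4. ∎

## 5. The local theorem

We use the equivariance of $\phi$ to eliminate the abelian part of a Hitchin fibre. For a stack over $K$, write $R\Gamma$ for pushforward to $\mathrm{DA}(K)$.

### 5.1. From global to semi-local

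**Lemma 5.1.** *Let $Q$ be a commutative algebraic group over an algebraically closed field $K$, and $F\subset Q(K)$ a finite subgroup. Let $C\in\mathrm{DA}(BQ)$ have underlying motive $C_0\in\mathrm{DA}(K)$.*

(a) *If $C_0^F=0$, then $R\Gamma(BQ,C)=0$.*

(b) *The converse holds if $Q$ is affine and $Q=F\times Q^0$.*

*Proof.* (a) Since $Q$ is commutative, $F$ acts on the identity functor of $\mathrm{DA}(BQ)$. It acts trivially on objects pulled back from $K$. So every map from such an object to $C$ factors through the summand $C^F$. This summand vanishes because $C_0^F$ does.

(b) The map $BF\to BQ$ is a $Q^0$-torsor, hence a composite of $\mathbb G_a$-torsors and $\mathbb G_m$-torsors. For a $\mathbb G_a$-torsor $f$ we have $f_*f^*C=C$. For a $\mathbb G_m$-torsor there is a triangle $C\langle-1\rangle\to C\to f_*f^*C$. So vanishing of $R\Gamma$ is preserved at each step, and $C_0^F=R\Gamma(BF,C)=0$. ∎

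Take $k=K$ and $a\in A_H(K)$. Let $\Sigma\subset X\setminus\{\infty\}$ be a finite closed set containing the zeros of the discriminant. Let $N_{G,\Sigma}$, $N_{H,\Sigma}$, $\Pi_\Sigma$ and $L_\Sigma$ be the products of the local objects of §1.2 over the geometric points of $\Sigma$. They are defined over $K$. The global character $\kappa$ restricts to the local ones [N, §§4.10, 8.4].

**Proposition 5.2.** *We have $h(\bar N_{G,\Sigma})_\kappa\cong h(\bar N_{H,\Sigma})_\kappa\langle-r\rangle$ in $\mathrm{DA}_c(K)$.*

*Proof.* Put $\Pi'=\Pi_\Sigma\times T_\infty$. This is the reduced group of pairs consisting of $b\in\mathsf P_a$ and a trivialization of $b$ on $X\setminus\Sigma$. The product formula [N, Proposition 4.15.1; BČ, §4.3] gives universal homeomorphisms
$$\mathcal X_G:=[N_{G,\Sigma}/\Pi']\to[\mathcal M_a/\mathsf P_a],\qquad\mathcal X_H:=[N_{H,\Sigma}/\Pi']\to[\mathcal M_{H,a}/\mathsf P_a].$$
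For the second map we use that the local and global symmetry groups of $G$ surject onto those of $H$ with the same kernel $H^0(J_{H,a}/J_a)$.

Let $\mathcal Z$ be the reduced pullback of $[\Gamma_a/\mathsf P_a]$ to $\mathcal X_G\times\mathcal X_H$. By (M1) and proper base change, $\theta$ induces $q_*\mathbf 1_{\mathcal Z}\to\mathbf 1_{\mathcal X_H}\langle-r\rangle$.

We claim that $\mathcal X_G\leftarrow\mathcal Z\to\mathcal X_H$ is a correspondence over $B\Pi'$, compatibly with its structure over $B\mathsf P_a$. Locally on a reduced test scheme, a point of $\mathcal Z$ consists of $n\in N_{G,\Sigma}$, $n_H\in N_{H,\Sigma}$, $b\in\mathsf P_a$, and a point of $\Gamma_a$ over $(n,bn_H)$. The torsors $\tau(n)$ and $\tau(n_H)$ are trivialized on $X\setminus\Sigma$. So Lemma 4.2 trivializes $b$ there, which lifts $b$ to $\tilde b\in\Pi'$.

By equivariance, replacing $(n,n_H)$ by $(xn,x'n_H)$ replaces $\tilde b$ by $x\tilde bx'^{-1}$. Thus $\tilde b$ is an isomorphism between the two $\Pi'$-torsors on $\mathcal Z$, and it lifts the given isomorphism of $\mathsf P_a$-torsors. This proves the claim.

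Put $Q=\Pi'/L_\Sigma$, an affine group. Then $\mathcal X_G=[\bar N_{G,\Sigma}/Q]$, and likewise for $H$. Viewing the correspondence over $BQ$, we get a morphism $\phi^{\rm loc}$ in $\mathrm{DA}(BQ)$. Its underlying morphism is
$$h(\bar N_{G,\Sigma})\to h(\bar N_{H,\Sigma})\langle-r\rangle.$$
We show that this is an isomorphism on $\kappa$-parts. For this we may assume $K=\bar K$.

The character $\kappa^{-1}$ defines invertible objects $\mathcal L$ on $B\mathsf P_a$ and on $BQ$, with the same pullback to $B\Pi'$. By the claim, the composite
$$R\Gamma(\mathcal X_G,\mathcal L)\to R\Gamma(\mathcal Z,\mathcal L)\to R\Gamma(\mathcal X_H,\mathcal L)\langle-r\rangle$$
equals both $R\Gamma(B\mathsf P_a,\phi_a\otimes\mathcal L)$ and $R\Gamma(BQ,\phi^{\rm loc}\otimes\mathcal L)$.

The first is an isomorphism, by Proposition 4.3 and Lemma 5.1(a) applied to the cone of $\phi_a\otimes\mathcal L$. Hence so is the second. Since $Q^0(K)$ is divisible, we can write $Q=F\times Q^0$. Lemma 5.1(b) then shows that the $\kappa$-part of the cone of $\phi^{\rm loc}$ vanishes. ∎

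### 5.2. Proof of Theorem B

The globalization follows [N, §8.6].

**Step 1: central characters.** A Galois-invariant character of $\pi_1(G)$ is a locally constant function on $\mathrm{Gr}_G$. Multiplication by this function shifts isotypic parts. So multiplying $\kappa$ by such a character, of finite order, changes neither $H$ nor the isomorphism class of $h(\bar N_G)_\kappa$. The same argument for $H$ gives $h(\bar N_H)_\kappa\cong h(\bar N_H)_1$.

Since $H$ is elliptic, $\mathbb X^{W_H\rtimes\Theta}=X_*(C)$ for a split central torus $C\subset G$. This lattice injects into the coinvariants $\pi_1(G)_\Theta$. So we can make $\kappa$ trivial on it. Passing to $G/C$ and $H/C$ then divides $\bar N_G$ and $\bar N_H$ by a finite subgroup of $\ker\kappa$, which does not change the $\kappa$-parts. We may therefore assume $\mathbb X^{W_H\rtimes\Theta}=0$, with $\Theta=\operatorname{Gal}(K'/K)$ and $\rho_\kappa=\operatorname{Spec}K'$.

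**Step 2: the curve.** Choose a linear action of $\Theta$ on $\mathbb P^n_K$, with $n\geq 2$, that is free outside codimension two. By Hilbert's Theorem 90, the free locus of $\mathbb P^n/\Theta$ has distinct $K$-points $v_0$ and $\infty$ whose fibres are $\operatorname{Spec}K'$ and the trivial torsor.

By Bertini, a general complete intersection curve $X$ of high degree through these points is smooth, geometrically connected, and contained in the free locus. The induced $\Theta$-torsor on $X$ is connected, because its fibre at $v_0$ is. It has a $K$-point over $\infty$, so it is geometrically connected. It extends $G$ and $H$ over $X$, and the centre of $H$ contains no split torus over $X_{\bar K}$.

**Step 3: the section.** The local motives depend only on $a_H$ modulo some power $t^m$ [N, Proposition 3.5.1]. The argument works over $K$. By Hensel's lemma, a nearby Kostant element is $G(K[[t]])$-conjugate to one that is close to the original and commutes with it. The Springer fibre of an element of $\mathfrak g^{\rm reg}(K[[t]])$ depends only on its centralizer.

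Write the pullback of $\mathfrak D_G$ to $\mathfrak c_H$ as $\mathfrak D_H+2\mathfrak R$. Take $\deg D$ large, and consider the affine space of sections of $\mathfrak c_{H,D}$ with the prescribed $m$-jet at $v_0$. By [N, §8.6], a dense open subset consists of anisotropic sections that are transverse to $\mathfrak D_H+\mathfrak R$ away from $v_0$.

Adding the choice of a regular lift at $\infty$ turns this affine space into an affine bundle over an open subset of $\mathfrak t$. Its $K$-points are dense. So we obtain a point of $A_H(K)$ with the required jet and transversality.

**Step 4: the other places.** Let $\Sigma'$ be the set of zeros of the discriminant other than $v_0$. Work first over $\bar K$, and let $v\in\Sigma'$.

Suppose the section meets $\mathfrak D_H$ at $v$. Then $d_v=1$, so both Springer fibres are discrete. Each is a single $\Pi_v$-orbit with stabilizer in $\ker\kappa$. Both $\kappa$-parts are $\mathbf 1$.

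Suppose the section meets $\mathfrak R$ at $v$. Then the local torus is split, and exactly one pair of roots $\pm\alpha$ vanishes, to order one. Moreover $\kappa(\alpha^\vee)\ne1$. We have $N_{H,v}=\mathbb X$, so $h(\bar N_{H,v})_\kappa=\mathbf 1$. The fibre $N_{G,v}$ is a union of projective lines, one joining $\lambda$ to $\lambda+\alpha^\vee$ for each $\lambda\in\mathbb X$ [N, §8.3]. Normalization gives a triangle
$$h(\bar N_{G,v})_\kappa\to\mathbf 1\oplus\mathbf 1\langle-1\rangle\to\mathbf 1.$$
The second map is the nonzero scalar $1-\kappa(\alpha^\vee)$ on the summand $\mathbf 1$. So $h(\bar N_{G,v})_\kappa\cong\mathbf 1\langle-1\rangle$.

Let $r'$ be the number of geometric points of the second kind. The irreducible components through the Kostant points are defined over $K$. Their trace maps
$$h(\bar N_{G,\Sigma'})_\kappa\to\mathbf 1\langle-r'\rangle,\qquad h(\bar N_{H,\Sigma'})_\kappa\to\mathbf 1$$
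are isomorphisms over $\bar K$ by the computation above, hence over $K$.

The intersection number of the section with $\mathfrak R$ is $r=r(a_H)+r'$. Apply Proposition 5.2 to $\Sigma=\Sigma'\cup\{v_0\}$, and use the Künneth formula. This gives
$$h(\bar N_G)_\kappa\langle-r'\rangle\cong h(\bar N_H)_\kappa\langle-r(a_H)-r'\rangle.$$
Cancel the twist and use Step 1. ∎

## 6. Proof of Corollary C

**Reduction to the elliptic case.** Every $H$ is an elliptic endoscopic group of a standard Levi subgroup $G_1\subset G$. Indeed, after conjugating the datum by $W$, one takes the centralizer of a generic element of $\mathbb X^{W_H\rtimes\Theta}$ that is dominant.

The Kostant elements of $G_1$ and $G$ are $G(K((t)))$-conjugate. To see this, add to the first the remaining negative simple root vectors. The result is conjugate to the first by the opposite unipotent radical, and to the second by Kostant's theorem.

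The Iwasawa decomposition gives a $\Pi$-equivariant piecewise morphism $N_G\to N_{G_1}$. Its fibres are iterated affine spaces of dimension $r_1=\frac12(\operatorname{val}\mathfrak D_G-\operatorname{val}\mathfrak D_{G_1})$ [KL, §5]. Isotypic parts of compactly supported motives are additive in equivariant stratifications. Hence
$$[h(\bar N_G)_\kappa]=\mathbb L^{r_1}[h(\bar N_{G_1})_\kappa].$$
Theorem B for $G_1$ proves the first assertion.

**Comparison with orbital integrals.** Apply formula (6.2.3) of [FLW], with the same connected model of $J_a$ and the same volume form on both sides. It gives
$$b\,O_a^\kappa=\chi_{\rm psf}(\bar N_G,\kappa),\qquad b\,O_{a_H}^{\rm stab}=\chi_{\rm psf}(\bar N_H,1).$$
Here $b$ is a power of $\mathbb L$ times the class of a connected commutative *affine* group. The class of a torus divides a power of some $\mathbb L^m-1$, so $b$ is a unit in the ring of motivic integrals. It remains to identify $\chi_{\rm psf}(Z,\kappa)$ with $[h(Z)_\kappa]$, for $Z$ proper with an action of a commutative algebraic group $Q$.

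This can be checked at each point of the parameter space of [FLW], by their Lemma 2.2.1. Call the residue field $K$. The parameters provide a cyclic extension $K'/K$, of sufficiently divisible degree, that splits $\pi_0(Q)$. All classes are multiplied by the idempotent of the parameter set. This idempotent vanishes over every field $K''$ with $K\subsetneq K''\subset K'$. By the projection formula it kills all classes induced from such fields.

By definition [FLW, §4.4],
$$\chi_{\rm psf}(Z,\kappa)=|\mathsf H|^{-1}\sum_{\xi\in\mathsf H}[h(Z^\xi)]\,[\kappa(\xi)]^{-1},\qquad\mathsf H=H^1(K'/K,\pi_0(Q)).$$
Here $Z^\xi$ is the twist of $Z$ and $[\kappa(\xi)]$ is a rank-one Artin motive. The sign convention is immaterial, since $\kappa$ and $\kappa^{-1}$ define the same $H$.

Decompose $h(Z^\xi)$ by the characters $\psi$ of $\pi_0(Q)$. The characters that are not Galois-invariant contribute induced classes. For invariant $\psi$ we have
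$$h(Z^\xi)_\psi\cong h(Z)_\psi\otimes\psi(\xi).$$
Indeed, by Lemma 2.2 the two descent data agree modulo $\otimes$-nilpotent morphisms, so the Galois average of the identity is an isomorphism.

For invariant $\psi\neq\kappa$, the sum $\sum_\xi[(\psi\kappa^{-1})(\xi)]$ is a multiple of $[h(\operatorname{Spec}K'')]$ for some $K''\ne K$. It is therefore killed as well. Only $[h(Z)_\kappa]$ remains. The first assertion now gives
$$O_a^\kappa=\mathbb L^{r(a_H)}\,O_{a_H}^{\rm stab}.\qquad∎$$
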